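\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hu}{\hat{u}}
\newcommand{\hv}{\hat{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Area}{Area}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
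\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Hamiltonian stable tori in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D12 (primary), 53C42, 58E12, 58J50 (secondary)}

\begin{document}
\maketitle

\section{Introduction}

A Lagrangian surface in a K\"ahler surface is \emph{Hamiltonian stationary} when
Hamiltonian deformations leave its area unchanged to first order. It is
\emph{Hamiltonian stable} when, in addition, they do not decrease the area to
second order. Y.-G.~Oh \cite{Oh1,Oh2} introduced these notions in order to study
the least area in a Hamiltonian isotopy class, a four-dimensional version of the
isoperimetric problem. In $\C P^2$ the counterparts of round circles are the
\emph{homogeneous tori}, that is, the unitary images of
\[
T_r=\big\{[r_1e^{i\theta_1}:r_2e^{i\theta_2}:r_3e^{i\theta_3}]\big\},
\qquad r_1,r_2,r_3>0,\quad r_1^2+r_2^2+r_3^2=1 .
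\]
All of them are Hamiltonian stable, by a theorem of H.~Ono \cite{Ono}.

\medskip\noindent
There are many other critical points. F.~H\'elein and P.~Romon \cite{HR} proved
that every Hamiltonian stationary torus in $\C P^2$ is a finite type solution of
an integrable system, the homogeneous tori being the vacuum solutions. R.~Hunter
and I.~McIntosh \cite{HM} then classified these tori by spectral data. Explicit
families are found in \cite{Mi1,MS}, and even the minimal ones come in families
of arbitrarily large dimension \cite{CM}. This theory does not say which of the
solutions are local minimizers, although these are the ones that matter for
Oh's problem and for the minimization scheme of R.~Schoen and J.~Wolfson
\cite{SW}.

\medskip\noindent
The answer is known for \emph{minimal} tori: F.~Urbano \cite{U} and S.~Chang
\cite{Ch} showed that only the Clifford torus is stable. Recently Y.~Luo, H.~Ma
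and J.~Yin \cite{LMY} proved that it is also the only embedded one. For a
minimal surface, stability just means that the first eigenvalue of the Laplacian
is at least $6$, and the conformal methods of \cite{LY,MR} apply. When the mean
curvature does not vanish this reduction is lost. The second variation is then a
fourth order form, whose coefficients involve the second fundamental form and
have no sign.

\medskip\noindent
The present paper settles the question for all tori. Its contents are as follows.
\begin{itemize}
\item The main result is Theorem \ref{main}: \emph{a Hamiltonian stationary
Lagrangian immersion of a torus into $\C P^2$ is Hamiltonian stable if and only
if it is an embedding onto a homogeneous torus}. No symmetry, embeddedness or
bound on the area is assumed. This is the analogue, for Oh's problem, of the
theorem of Barbosa and do Carmo \cite{BdC} on stable surfaces of constant mean
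curvature. It follows that the homogeneous tori are the only closed orientable
embedded Lagrangian surfaces which locally minimize area in their Hamiltonian
isotopy class (Corollary \ref{minimizers}).

\item Instability is made quantitative in Theorem \ref{growth}: \emph{there are
universal constants $c,c'>0$ such that every Hamiltonian stationary torus in
$\C P^2$ has Hamiltonian index at least $c\Area-c'$}.

\item Both results come from an inequality which holds in every genus $g$
(Theorem \ref{index}). The Legendrian lift of the surface is annihilated by a
scalar magnetic Schr\"odinger operator, and the number of non-positive
eigenvalues of this operator is at most $3(g+\text{index})$.

\item The tool behind this inequality is an identity (Theorem \ref{doubling}).
Up to a square, \emph{two} copies of the fourth order second variation add up to
a single form of second order. The identity applies to vector fields without
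harmonic part. A quaternionic symmetry halves the number of linear conditions
that this restriction imposes on our test fields, and on a torus the resulting
count is sharp.
\end{itemize}

\noindent
Several ingredients have earlier sources. Summing a second variation over the
projections of constant vectors goes back to Lawson and Simons \cite{LS}, and
comparing the second variations of area and energy to Ejiri and Micallef
\cite{EM}. Our second order form is the Hessian of the energy with a Lagrange
multiplier, a functional used in $\C^2$ by Gaia, Orriols and Rivi\`ere \cite{GOR}
and by Gaia, Li and Orriols \cite{GLO}. The pairing of exact with coexact
variations is classical for minimal Lagrangian surfaces \cite{U}, and Micallef
and Wolfson \cite{MW} pair a harmonic form with its conjugate on Hamiltonian
stationary ones. Quaternions were brought into the subject in \cite{HRq}, and
the Schr\"odinger operator appears in Mironov's work \cite{Mi2}. The use of
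Fourier modes as test functions on a torus follows \cite{LY,MR}.

\medskip\noindent
We do not prove Oh's conjecture that the homogeneous tori minimize area
\emph{globally} in their Hamiltonian isotopy classes; in $\C P^n$, $n\geq3$, most
of them do not \cite{IO}. Nor do we classify stable immersed surfaces of genus
at least two.

\medskip\noindent
\emph{Notations} --- The Hermitian product $(a|b)$ on $\C^3$ is linear in $a$,
and $a^\dagger$ is the conjugate transpose of $a$. The metric of $\C P^2$ makes
the Hopf map $S^5\to\C P^2$ a Riemannian submersion, so that its Ricci curvature
is $6$. An integral with no specified measure is taken over the surface, with
respect to the induced area.

\section{Geometrical description of the second variation}

\subsection{The Legendrian lift and the cubic form}
Let $\Sigma$ be a closed connected oriented surface of genus $g$ and let
$u:\Sigma\to\C P^2$ be a smooth Lagrangian immersion. We write
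$\langle\cdot,\cdot\rangle$ for the induced metric, $K$ for its curvature and $j$
for the rotation by $\pi/2$ in $T\Sigma$. In a positive orthonormal frame
$(e_1,e_2)$ we set
$\curl X=\langle\nabla_{e_1}X,e_2\rangle-\langle\nabla_{e_2}X,e_1\rangle$. Thus
\begin{equation}\label{divcurl}
\dv (jX)=-\curl X,\qquad \curl (jX)=\dv X .
\end{equation}
Endomorphisms of $T\Sigma$ are paired by $\langle S,S'\rangle=\tr({}^tS\,S')$.

The curvature of the Hopf connection is a multiple of the K\"ahler form
$\omega$, so its pull-back by $u$ is flat. Hence $u$ has a horizontal lift
$\hu:\widetilde\Sigma\to S^5$, defined on the universal cover. For deck
transformations $\gamma$ it satisfies $\hu\circ\gamma=\chi(\gamma)\hu$, where the
character $\chi:\pi_1(\Sigma)\to S^1$ is the \emph{holonomy} of $u$. The vectors
$\hu$, $d\hu(e_1)$, $d\hu(e_2)$ form a unitary basis of $\C^3$:
\begin{equation}\label{frame}
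\hu\,\hu^\dagger+\sum_a d\hu(e_a)\,d\hu(e_a)^\dagger=\Id .
\end{equation}

The second fundamental form is described by endomorphisms $C_X$ of $T\Sigma$,
defined by
\begin{equation}\label{structure}
(\nabla d\hu)(X,Y)=-\langle X,Y\rangle\,\hu+i\,d\hu(C_XY).
\end{equation}
The cubic form $C(X,Y,Z)=\langle C_XY,Z\rangle$ is totally symmetric. Put
\[
H=\sum_aC_{e_a}e_a,\qquad \eta(X)=\langle H,X\rangle=\tr C_X .
\]
The mean curvature vector of $u$ is $J\,du(H)$, and $\eta$ is the differential of
the Lagrangian angle. The Codazzi equation says that $\nabla C$ is totally
symmetric. In particular $\nabla\eta$ is symmetric and
$\sum_a(\nabla_{e_a}C)(e_a,\cdot,\cdot)=\nabla\eta$. The Gauss equation and its
trace read
\begin{align}
[C_X,C_Y]Z&=(K-1)\big(\langle Y,Z\rangle X-\langle X,Z\rangle Y\big),\label{gauss}\\
|C_X|^2&=C(H,X,X)+(1-K)|X|^2.\label{ricci}
\end{align}

\subsection{Hamiltonian stationary and Hamiltonian stable surfaces}
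A deformation $u_t$ of $u$ through Lagrangian immersions is \emph{Hamiltonian} if
the $1$-forms $\omega(\partial_tu_t,du_t(\cdot))$ are exact. Such a deformation
preserves the holonomy. Every field $J\,du(\nabla f)$, with
$f\in C^\infty(\Sigma,\R)$, is the initial velocity of one.

We use two results of Oh \cite{Oh2}. First, $u$ is Hamiltonian stationary if and
only if $\dv H=0$, that is, $\eta$ is harmonic. Second, in that case the second
derivative of the area along a Hamiltonian deformation with initial velocity
$J\,du(\nabla f)$ equals
\begin{equation}\label{Q}
Q(f)=\int(\Delta f)^2-6|\nabla f|^2-2\,C(H,\nabla f,\nabla f)+\eta(\nabla f)^2 .
\end{equation}

\begin{definition}
The \emph{Hamiltonian index} $\ind(u)$ of a Hamiltonian stationary immersion is
the largest dimension of a subspace of $C^\infty(\Sigma,\R)$ on which $Q$ is
negative definite. We call $u$ \emph{Hamiltonian stable} if $\ind(u)=0$.
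\end{definition}

Until the end of Section 4 the immersion $u$ is Hamiltonian stationary.

\subsection{A Schr\"odinger operator which annihilates the lift}
Let $\cS$ be the space of smooth functions $s:\widetilde\Sigma\to\C$ such that
$s\circ\gamma=\chi(\gamma)s$ for all $\gamma$. These are the sections of a flat
Hermitian line bundle over $\Sigma$. Define
\[
\cL s=-\Delta s+i\,ds(H)-2s .
\]
Since $\dv H=0$, this elliptic operator is symmetric. Its quadratic form is
\begin{equation}\label{E}
E(s)=\int|ds|^2-\Im\big(\bar s\,ds(H)\big)-2|s|^2 .
\end{equation}
On vector or matrix valued maps with entries in $\cS$, we let $\cL$ act on each
entry and let $E$ be the sum over the entries. We write
$E(V,V')=\Re\int(\cL V|V')$ for the associated real symmetric bilinear form.

The trace of \eqref{structure} says that $\cL\hu=0$. By \eqref{frame} the three
components of $\hu$ are linearly independent. So, if we denote by
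\[
\nu(u)=\text{the number of eigenvalues $\leq0$ of $\cL$ on $\cS$}
\]
(counted with complex multiplicity), then
\begin{equation}\label{nu3}
\nu(u)\geq3,\qquad\text{and if }\nu(u)=3\text{ then }E\geq0\text{ on }\cS .
\end{equation}

\section{A second order form which contains the second variation twice}

A vector field along $u$ lifts to a map $V\in\cS\otimes\C^3$ with $(V|\hu)=0$.
Such a map can be written uniquely as
\[
V=d\hu(T)+i\,d\hu(A),
\]
where $T$ and $A$ are real vector fields on $\Sigma$. We abbreviate this as
$V=(T,A)$, and we define
\[
\cE(V)=E(V)-4\int|A|^2 .
\]
This form is the Hessian at $u$ of $v\mapsto\frac12\int|dv|^2\pm\int G\,v^*\omega$,
where $G$ is a multivalued harmonic conjugate of the Lagrangian angle. That
interpretation motivates the definition but will not be used.

\subsection{A splitting of the cubic form}
For a vector field $X$, let $DX$ be the trace-free symmetric part of $\nabla X$
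and let $N_X$ be the trace-free part of $C_X$. We split $N_X$ as
\[
N_X=C^\circ_X+\tfrac14P_X,\qquad P_X=X\otimes H+H\otimes X-\eta(X)\,\Id .
\]
Then $C^\circ$ is the totally trace-free part of the cubic form. Identify a
tangent plane with $\C$, so that $j$ becomes multiplication by $i$. Trace-free
symmetric endomorphisms become antilinear maps, and we have
$P_XY=HX\bar Y$ and $C^\circ_XY=c\,\bar X\bar Y$ for some number $c$. Therefore
\begin{equation}\label{jrules}
D(jX)=j\,DX,\qquad P_{jX}=j\,P_X,\qquad C^\circ_{jX}=-j\,C^\circ_X .
\end{equation}
The Bochner formula $\int|\nabla X|^2=\int(\dv X)^2+(\curl X)^2-K|X|^2$ and the
pointwise identity $|\nabla X|^2=|DX|^2+\frac12(\dv X)^2+\frac12(\curl X)^2$ give
\begin{equation}\label{bochner}
2\int|DX|^2=\int|\nabla X|^2-K|X|^2=\int(\dv X)^2+(\curl X)^2-2K|X|^2 .
\end{equation}

\begin{lemma}\label{expansion}
For every $V=(T,A)$,
\begin{gather}
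\int\langle DT,P_A\rangle=\int-(\dv A)\,\eta(T)+(\curl A)\,\eta(jT),\label{P}\\
E(V)=\int2|DT|^2+2|DA|^2-4\langle DT,C^\circ_A\rangle
+(\dv A)\,\eta(T)+(\curl A)\,\eta(jT).\label{EV}
\end{gather}
\end{lemma}

\begin{proof}
Apply the divergence theorem to $C_AT$, $\eta(A)T$, $\eta(T)A$ and
$\langle T,A\rangle H$. By the Codazzi equation and $\dv H=0$ we get
\begin{align}
0&=\int\nabla\eta(A,T)+\langle\nabla T,C_A\rangle+\langle\nabla A,C_T\rangle,\label{d1}\\
0&=\int\nabla\eta(A,T)+\eta(A)\dv T+\eta(\nabla_TA),\label{d2}\\
0&=\int\nabla\eta(A,T)+\eta(T)\dv A+\eta(\nabla_AT),\label{d3}\\
0&=\int\langle\nabla_HT,A\rangle+\langle\nabla_HA,T\rangle.\label{d4}
\end{align}
We also have the pointwise identity
\begin{equation}\label{d5}
\eta(\nabla_TA)-\langle\nabla_HA,T\rangle=(\curl A)\,\eta(jT).
\end{equation}
Since $P_A$ is symmetric and trace-free,
$\langle DT,P_A\rangle=\eta(\nabla_AT)+\langle\nabla_HT,A\rangle-\eta(A)\dv T$.
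Treat the three terms by \eqref{d3}, \eqref{d4} and \eqref{d2} respectively, and
use \eqref{d5}. This gives \eqref{P}.

Next, \eqref{structure} yields
\[
dV(X)=-\big(\langle X,T\rangle+i\langle X,A\rangle\big)\hu
+d\hu(\nabla_XT-C_XA)+i\,d\hu(\nabla_XA+C_XT).
\]
Insert this into \eqref{E}. The terms which are quadratic in $T$ are
\[
|\nabla T|^2+|C_T|^2-|T|^2-C(H,T,T)=|\nabla T|^2-K|T|^2,
\]
by \eqref{ricci}. By \eqref{bochner} they integrate to $2\int|DT|^2$. The terms
which are quadratic in $A$ give $2\int|DA|^2$ in the same way. The mixed terms are
\[
\int-2\langle\nabla T,C_A\rangle+2\langle\nabla A,C_T\rangle
+\langle\nabla_HT,A\rangle-\langle\nabla_HA,T\rangle .
\]
By \eqref{d1}, \eqref{d2}, \eqref{d4} and \eqref{d5}, they equal
\[
\int-4\langle\nabla T,C_A\rangle+2\eta(A)\dv T+2(\curl A)\,\eta(jT)
=\int-4\langle DT,N_A\rangle+2(\curl A)\,\eta(jT).
\]
Writing $N_A=C_A^\circ+\frac14P_A$ and using \eqref{P}, we obtain \eqref{EV}.
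\end{proof}

\subsection{A quaternionic symmetry}
Multiplication by $i$, which sends $(T,A)$ to $(-A,T)$, obviously preserves $E$.
By \eqref{EV}, \eqref{jrules} and \eqref{divcurl}, the map
$(T,A)\mapsto(jT,-jA)$ preserves $E$ as well; it exchanges the last two terms of
\eqref{EV}. These two complex structures anticommute. We need their product
\[
R(T,A)=(-jA,-jT).
\]
It preserves $E$ and satisfies $R^2=-\Id$. Consequently
\begin{equation}\label{R}
E(RV,V')=-E(V,RV'),\qquad E(V+RV)=2E(V).
\end{equation}

\subsection{The doubling formula}
Call a vector field \emph{harmonic} if its divergence and its curl vanish.
Harmonic fields form a $j$-invariant space of real dimension $2g$. By Hodge
theory, the fields $L^2$-orthogonal to this space are those of the form
$\nabla f+j\nabla h$.

\begin{theorem}\label{doubling}
For all real functions $f,h$ and every vector field $T$ on $\Sigma$,
\[
\cE(T,\nabla f+j\nabla h)=Q(f)+Q(h)+2\int\big|DT-N_{\nabla f}+jN_{\nabla h}\big|^2 .
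\]
\end{theorem}

\begin{proof}
Let $A=\nabla f+j\nabla h$, so that $\dv A=\Delta f$ and $\curl A=\Delta h$.
Applying \eqref{P} to $\nabla f$ and to $j\nabla h$ gives
\[
\int\Delta f\;\eta(T)=-\int\langle DT,P_{\nabla f}\rangle,\qquad
\int\Delta h\;\eta(jT)=\int\langle DT,jP_{\nabla h}\rangle .
\]
Moreover $C^\circ_A=C^\circ_{\nabla f}-jC^\circ_{\nabla h}$. So the last three
terms of \eqref{EV} integrate to $-4\int\langle DT,M\rangle$, where
$M=N_{\nabla f}-jN_{\nabla h}$. Completing the square and applying
\eqref{bochner} to $A$, we find
\begin{equation}\label{rest}
\cE(T,A)-2\int|DT-M|^2=\int(\Delta f)^2+(\Delta h)^2-(2K+4)|A|^2-2|M|^2 .
\end{equation}

We have $|N_X|^2=|C_X|^2-\frac12\eta(X)^2$. By \eqref{ricci}, the terms of
\eqref{rest} which are quadratic in $f$ therefore add up to $Q(f)$. Likewise,
those which are quadratic in $h$ add up to $Q(h)$. For the mixed terms,
\eqref{gauss} gives
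\[
\langle N_X,jN_Y\rangle=\tfrac12\tr\big(j\,[C_Y,C_X]\big)=(K-1)\langle X,jY\rangle .
\]
So the mixed terms contribute
\[
\int\big(-2(2K+4)+4(K-1)\big)\langle\nabla f,j\nabla h\rangle
=-12\int\langle\nabla f,j\nabla h\rangle=0 .\qedhere
\]
\end{proof}

\section{The index controls the spectrum of the Schr\"odinger operator}

This section is devoted to the following inequality.

\begin{theorem}\label{index}
Let $u$ be a Hamiltonian stationary Lagrangian immersion into $\C P^2$ of a closed
connected oriented surface of genus $g$. Then
\[
\nu(u)\leq3\big(g+\ind(u)\big).
\]
\end{theorem}

\subsection{Construction of test fields}
For $s\in\cS$ and $w\in\C^3$, let
\[
V_{s,w}=s\,\big(w-(w|\hu)\hu\big),\qquad U_{s,w}=V_{s,w}+R\,V_{s,w}.
\]
If $V_{s,w}=(T,A)$, then $U_{s,w}=(T-jA,A-jT)$. We denote the second component of
$U_{s,w}$ by $B_{s,w}=A-jT$.

For a tangent vector $Y$, put
\[
\partial_Y\hu=d\hu(Y)-i\,d\hu(jY),\qquad\text{so that}\quad
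\partial_{jY}\hu=i\,\partial_Y\hu,\quad|\partial_Y\hu|^2=2|Y|^2 .
\]
From $\langle T,Y\rangle+i\langle A,Y\rangle=s\,(w|d\hu(Y))$ we obtain
\begin{equation}\label{B}
\langle B_{s,w},Y\rangle=\langle A,Y\rangle+\langle T,jY\rangle
=\Im\big(s\,(w|\partial_Y\hu)\big).
\end{equation}
This is the reason for using $U_{s,w}$ rather than $V_{s,w}$. By \eqref{B}, the
three complex conditions $\int\bar s\,\partial_Y\hu=0$ make $B_{s,w}$ orthogonal
to both $Y$ and $jY$, for every $w$. With $V_{s,w}$ six conditions would be
needed.

\begin{lemma}\label{trace}
If $w$ runs through an orthonormal basis of $\C^3$ over $\R$, then
\[
\sum_w\cE(U_{s,w})=8E(s).
\]
\end{lemma}

\begin{proof}
We have $V_{s,w}=s\,\Pi w$, with $\Pi=\Id-\hu\hu^\dagger$. This projection
satisfies $|\Pi|^2=2$, $\tr(\Pi\,d\Pi)=0$ and $|d\Pi|^2=2|d\hu|^2=4$. Hence
\[
\sum_wE(V_{s,w})=2E(s\Pi)=2\int2|ds|^2+4|s|^2-2\Im\big(\bar s\,ds(H)\big)-4|s|^2
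=4E(s)+8\int|s|^2 .
\]
By \eqref{B}, $\sum_w|B_{s,w}|^2=|s|^2\sum_a|\partial_{e_a}\hu|^2=4|s|^2$.
Finally \eqref{R} gives $\cE(U_{s,w})=2E(V_{s,w})-4\int|B_{s,w}|^2$, and the
result follows by summation.
\end{proof}

The next lemma handles the case of equality.

\begin{lemma}\label{null}
Suppose that $\cL s=0$, and that $\cE\big(U_{s,w},(T',0)\big)=0$ for every
$w\in\C^3$ and every vector field $T'$. Then $s=0$.
\end{lemma}

\begin{proof}
The function $\zeta=s\,(w|\hu)$ is single valued on $\Sigma$, and
$V_{s,w}=sw-\zeta\hu$. Since $\cL s=0$ and $\cL\hu=0$,
\[
\cL V_{s,w}=2\,d\hu(\nabla\zeta)+\big(\Delta\zeta-i\,d\zeta(H)\big)\hu ,
\]
where $d\hu$ is extended by complex linearity. For every pair $(T',A')$ it
follows that
\[
E\big(V_{s,w},(T',A')\big)
=2\int\langle\nabla\Re\zeta,T'\rangle+\langle\nabla\Im\zeta,A'\rangle .
\]
Now $R(T',0)=(0,-jT')$, and $\cE$ agrees with $E$ when one argument has the form
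$(T',0)$. So the hypothesis and \eqref{R} give
\[
0=E\big(V_{s,w},(T',jT')\big)
=2\int\langle\nabla\Re\zeta-j\nabla\Im\zeta,\,T'\rangle
\]
for all $T'$. Thus $\nabla\Re\zeta=j\nabla\Im\zeta$, so $\zeta$ is harmonic and
hence constant. As $w$ is arbitrary, $\bar s\,\hu$ is constant, which means that
$d\bar s\,\hu+\bar s\,d\hu=0$. The vectors $\hu$ and $d\hu(e_1)$ are linearly
independent over $\C$, so $s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{index}}
Let $m=\ind(u)$, which we may assume to be finite. Let $f_1,\dots,f_m$ span a
subspace on which $Q$ is negative definite. By maximality, $Q\geq0$ on the
$Q$-orthogonal complement of this subspace. Integrating by parts, we can write
$Q(f,f_l)=\int f\psi_l$, where $\psi_l$ is smooth and has mean zero. Solving
$-\Delta\varphi_l=\psi_l$, we get
$Q(f,f_l)=\int\langle\nabla f,\nabla\varphi_l\rangle$.

Let $\cY$ be the real span of the harmonic fields, the $\nabla\varphi_l$ and the
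$j\nabla\varphi_l$. With the complex structure $j$, it has complex dimension at
most $g+m$. If $A$ is $L^2$-orthogonal to $\cY$, then $A=\nabla f+j\nabla h$ with
$Q(f,f_l)=Q(h,f_l)=0$ for every $l$. Theorem \ref{doubling} therefore shows that
\begin{equation}\label{positive}
\cE\geq0\quad\text{on}\quad\mathcal V=\{(T,A):A\perp\cY\}.
\end{equation}

Suppose that $\nu(u)>3(g+m)$. The requirement
\[
\int\bar s\,\partial_Y\hu=0\quad\text{for all }Y\in\cY
\]
amounts to at most $3(g+m)$ complex linear conditions on $s$. So it is met by
some $s\neq0$ in the sum of the eigenspaces of $\cL$ with non-positive
eigenvalue. By \eqref{B}, all the fields $U_{s,w}$ belong to $\mathcal V$. Then
\eqref{positive} and Lemma \ref{trace} give
\[
0\leq\sum_w\cE(U_{s,w})=8E(s)\leq0 .
\]
Hence $E(s)=0$, which for such an $s$ means that $\cL s=0$. Moreover
$\cE(U_{s,w})=0$ for each $w$ in the basis. A null vector of a non-negative
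quadratic form lies in its kernel. By linearity in $w$, every $U_{s,w}$ is thus
$\cE$-orthogonal to $\mathcal V$, and in particular to all the fields $(T',0)$.
Lemma \ref{null} now gives $s=0$, a contradiction. \qed

\section{All Hamiltonian stable tori are homogeneous}

We now come to the main result.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed connected orientable surface of genus at most one, and
let $u:\Sigma\to\C P^2$ be a Hamiltonian stationary Lagrangian immersion. Then
$u$ is Hamiltonian stable if and only if it is an embedding onto a homogeneous
torus.
\end{theorem}

The ``if'' part is due to Ono \cite{Ono}, and Section 6 gives another proof of
it. If $u$ is stable, Theorem \ref{index} and \eqref{nu3} give
$3\leq\nu(u)\leq3g$. This excludes the sphere, and on a torus it shows that
$E\geq0$. So it remains to prove Proposition \ref{ground} below.

\subsection{Fourier expansion of the lift}
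Let $u$ be any Lagrangian immersion of a torus, and let $\cA$ be its area. By
uniformization we may write $\Sigma=\R^2/\Gamma$, where $\Gamma$ has covolume $1$
and the induced metric is $e^{2\rho}|dz|^2$. We also write $dz$ for Lebesgue
measure. Set
\[
\Gamma^*=\{k\in\R^2:k\cdot\Gamma\subset2\pi\Z\},\qquad
\Lambda=\{k\in\R^2:e^{ik\cdot\gamma}=\chi(\gamma)\text{ for all }\gamma\in\Gamma\}.
\]
Then $\Lambda$ is a translate of $\Gamma^*$, and every $s\in\cS$ has an expansion
$s=\sum_{k\in\Lambda}s_ke^{ik\cdot z}$. We have $|\hu|^2=1$,
$(\partial_a\hu|\hu)=0$ and $|\partial_a\hu|^2=e^{2\rho}$ for $a=1,2$. With
$k=(k^1,k^2)$, Parseval's identity turns these relations into
\begin{equation}\label{moments}
\sum_k|\hu_k|^2=1,\qquad\sum_kk\,|\hu_k|^2=0,\qquad
\sum_k(k^1)^2|\hu_k|^2=\sum_k(k^2)^2|\hu_k|^2=\cA .
\end{equation}

If $u$ is Hamiltonian stationary, the harmonic form $\eta$ has constant
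coefficients. We denote by $b\in\R^2$ the vector of these coefficients. Then
\begin{equation}\label{flat}
\begin{gathered}
\cL s=e^{-2\rho}\big(-\partial_1^2s-\partial_2^2s+i\,b\cdot\partial s\big)-2s,\\
E(s)=\sum_k\big(|k|^2-b\cdot k\big)|s_k|^2-2\int|s|^2e^{2\rho}\,dz ,
\end{gathered}
\end{equation}
where $\partial s=(\partial_1s,\partial_2s)$.

\subsection{Tori whose lift is a ground state}

\begin{proposition}\label{ground}
Let $u$ be a Hamiltonian stationary Lagrangian immersion of a torus such that
$E\geq0$ on $\cS$. Then $u$ is an embedding onto a homogeneous torus.
\end{proposition}

\begin{proof}
Let $e(k)=|k|^2-b\cdot k-2\cA$. The zero set of $e$ is a circle $\mathcal C$
centred at $b/2$. For $k\in\Lambda$, \eqref{flat} gives
$e(k)=E(e^{ik\cdot z})\geq0$. So no point of $\Lambda$ lies strictly inside
$\mathcal C$. On the other hand $\sum_ke(k)|\hu_k|^2=0$ by \eqref{moments}. Hence
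the set
\[
S=\{k\in\Lambda:\hu_k\neq0\}
\]
is contained in $\mathcal C$, and in particular it is finite.

For $k\in S$, the function $e^{ik\cdot z}$ is a null vector of the non-negative
form $E$. It is therefore annihilated by $\cL$, and \eqref{flat} gives
$e^{2\rho}\equiv\cA$. Identity \eqref{frame} now reads
\begin{equation}\label{ident}
\sum_{k,l\in S}\Big(1+\frac{k\cdot l}{\cA}\Big)\,\hu_k\hu_l^\dagger\,
e^{i(k-l)\cdot z}=\Id .
\end{equation}
For distinct $k,l\in\mathcal C$, the only pairs of points of $\mathcal C$ with
difference $k-l$ are $(k,l)$ and $(b-l,b-k)$.

Suppose that $S$ contained two antipodal points $k$ and $l=b-k$. The frequency
$k-l$ would then occur only once in \eqref{ident}, which would force
$k\cdot l=-\cA$. But $e(k)=0$ gives $k\cdot l=-2\cA$. So $S$ contains no
antipodal pair.

It follows that each non-zero frequency occurs at most once in \eqref{ident}.
Hence $k\cdot l=-\cA$ for all distinct $k,l\in S$. This says that the vectors
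$(\sqrt\cA,k)\in\R^3$, for $k\in S$, are mutually orthogonal, so $S$ has at most
three elements. The constant term of \eqref{ident} is
\[
\sum_{k\in S}\big(1+|k|^2/\cA\big)\,\hu_k\hu_k^\dagger=\Id .
\]
Therefore $S=\{k_1,k_2,k_3\}$ has exactly three elements, and the vectors
$\hu_{k_1},\hu_{k_2},\hu_{k_3}$ are mutually orthogonal. After a unitary
transformation,
\[
u(z)=\big[r_1e^{i(k_1-k_3)\cdot z}:r_2e^{i(k_2-k_3)\cdot z}:r_3\big],
\qquad r_n=|\hu_{k_n}| .
\]

Apart from its vertices, the closed triangle $k_1k_2k_3$ lies strictly inside
$\mathcal C$. So it contains no other point of $\Lambda$, and by Pick's theorem
$k_1-k_3$ and $k_2-k_3$ form a basis of $\Gamma^*$. Thus $u$ is a diffeomorphism
from $\R^2/\Gamma$ onto $T_r$.
\end{proof}

\subsection{The index grows with the area}
We use the two-dimensional case of a theorem of Grigor'yan, Nadirashvili and Sire
\cite{GNS}: \emph{there is a constant $c_0>0$ such that, for every Riemannian
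metric on the $2$-torus and every bounded real function $W$ of arbitrary sign,
the operator $-\Delta-W$ has at least $c_0\int W$ negative eigenvalues.}

\begin{theorem}\label{growth}
Every Hamiltonian stationary Lagrangian immersion $u$ of a torus into $\C P^2$
satisfies
\[
\ind(u)\geq\frac{c_0}{24}\big(\Area(u)-12\big)-1 .
\]
\end{theorem}

\begin{proof}
Rotate the coordinates so that $(\ell,0)$ is a shortest non-zero vector of
$\Gamma$. Then $\ell^2\leq2/\sqrt3$. The set $\Lambda$ is a union of vertical
rows, in each of which consecutive points are at distance $2\pi\ell$.

Let $\alpha\leq0<\alpha'$ be the abscissae of two consecutive rows. Then
$(k^1-\alpha)(k^1-\alpha')\geq0$ on $\Lambda$, so \eqref{moments} gives
$-\alpha\alpha'\leq\cA$. The probability measure on $\{\alpha,\alpha'\}$ with
mean zero has second moment $-\alpha\alpha'$. Within each of the two rows,
distribute its mass over two consecutive points so that the mean ordinate is
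zero. This adds at most $\pi^2\ell^2<12$ to the second moment. We obtain points
$k_1,\dots,k_4\in\Lambda$ and weights $t_n\geq0$ with
\[
\sum_nt_n=1,\qquad\sum_nt_nk_n=0,\qquad\sum_nt_n|k_n|^2\leq\cA+12 .
\]

For a real function $\varphi$ on $\Sigma$, \eqref{flat} gives
\[
\sum_nt_nE\big(\varphi e^{ik_n\cdot z}\big)\leq
\int\big(|\partial\varphi|^2-W\varphi^2\big)\,dz,
\qquad W=2e^{2\rho}-\cA-12 .
\]
The left hand side is non-negative as soon as the four functions
$\varphi e^{ik_n\cdot z}$ are orthogonal to all eigenfunctions of $\cL$ with
non-positive eigenvalue. This amounts to at most $8\nu(u)$ real linear conditions
on $\varphi$. So the form on the right has index at most $8\nu(u)$. Since
$\int W\,dz=\cA-12$, the theorem quoted above gives $8\nu(u)\geq c_0(\cA-12)$. We
conclude by Theorem \ref{index}.
\end{proof}

\section{Homogeneous tori and the minimization problem}

We now prove that homogeneous tori are stable. The argument shows more: they
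minimize area on an explicit set of competitors, defined by a condition on the
conformal structure only.

Let $\Sigma=\R^2/\Gamma$. Given $r$, choose $\kappa_1,\kappa_2,\kappa_3$ such that
$\kappa_1-\kappa_3$ and $\kappa_2-\kappa_3$ form a basis of $\Gamma^*$ and
$\sum_nr_n^2\kappa_n=0$. Then
\[
\hu_r(z)=\big(r_1e^{i\kappa_1\cdot z},\,r_2e^{i\kappa_2\cdot z},\,
r_3e^{i\kappa_3\cdot z}\big)
\]
is the horizontal lift of an embedding $u_r$ onto $T_r$. Its metric and its cubic
form have constant coefficients, so $u_r$ is Hamiltonian stationary.

We regard the $\kappa_n$ as classes in $H^1(\Sigma,\R)$. Every conformal
structure on $\Sigma$ makes this space a Euclidean plane, through the $L^2$ norm
of harmonic forms. For $\{n,n',n''\}=\{1,2,3\}$ put
\[
p_n=(\kappa_{n'}-\kappa_n)\cdot(\kappa_{n''}-\kappa_n).
\]
The triangle $\kappa_1\kappa_2\kappa_3$ has no obtuse angle exactly when
$p_1,p_2,p_3\geq0$.

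For the conformal structure of $u_r$ itself, the triangle is acute. Indeed, in
isometric linear coordinates the real $3\times3$ matrix with rows
$r_n(1,\kappa_n)$ has orthonormal columns, hence orthonormal rows. So
$\kappa_n\cdot\kappa_{n'}=-1$ for $n\neq n'$, and $p_n$ is a positive multiple of
$1+|\kappa_n|^2$.

\begin{proposition}\label{acute}
Let $v:\Sigma\to\C P^2$ be a Lagrangian immersion with the same holonomy as
$u_r$. Suppose that the triangle $\kappa_1\kappa_2\kappa_3$ has no obtuse angle
for the conformal structure induced by $v$. Then $\Area(v)\geq\Area(T_r)$. In
particular $u_r$ is Hamiltonian stable.
\end{proposition}

\begin{proof}
Use the flat coordinates attached to $v$ in Section 5.1, and represent the
$\kappa_n$ by constant forms in these coordinates. The points of $\Lambda$ are
the combinations $k=\sum_nm_n\kappa_n$ with $m_n\in\Z$ and $\sum_nm_n=1$. Since
$|\kappa_n-\kappa_{n'}|^2=p_n+p_{n'}$, we have Selling's identity
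\[
|k|^2=\sum_nm_n|\kappa_n|^2+\sum_np_n\,m_n(m_n-1),
\]
and the last sum is non-negative. Average this identity with the weights
$|\hv_k|^2$. By \eqref{moments} the mean of $k$ is zero, so the mean of $m_n$ is
$r_n^2$. We get
\[
2\Area(v)\geq\sum_nr_n^2|\kappa_n|^2 .
\]
The right hand side is twice the Dirichlet energy of the parametrization
$z\mapsto[r_ne^{i\kappa_n\cdot z}]_n$ of $T_r$. Hence it is at least
$2\Area(T_r)$.

A Hamiltonian deformation of $u_r$ preserves the holonomy, and the triangle stays
acute for small times. So the area has a local minimum along every such
deformation, and $Q\geq0$.
\end{proof}

This completes the proof of Theorem \ref{main}. We end with its consequence for
Oh's problem.

\begin{corollary}\label{minimizers}
A closed connected orientable embedded Lagrangian surface $L\subset\C P^2$ is a
$C^1$-local minimizer of area in its Hamiltonian isotopy class if and only if it
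is a homogeneous torus. In particular, in a Hamiltonian isotopy class of such
surfaces which contains no homogeneous torus, the infimum of the area is not
attained by any smooth surface of the class.
\end{corollary}

\begin{proof}
Since $\int_L\omega=0$, the surface $L$ is null-homologous. Its normal bundle is
isomorphic to $T^*L$, so its Euler characteristic vanishes and $L$ is a torus. If
$L$ is a local minimizer, then it is Hamiltonian stationary and Hamiltonian
stable, and Theorem \ref{main} applies.

Conversely, consider a surface which is Hamiltonian isotopic and $C^1$-close to
$T_r$. In a Weinstein neighbourhood it is the graph of a small closed $1$-form on
$T_r$, and we must check that its holonomy is that of $u_r$. The image of the
holonomy is a subgroup of $S^1$ which is invariant under Hamiltonian isotopy, but
this alone does not determine the character. So here, as usual, closeness is
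understood along the isotopy: the competitors are the end points of Hamiltonian
isotopies which stay $C^1$-close to $T_r$. They are parametrized by Hamiltonian
deformations of $u_r$, and the triangle $\kappa_1\kappa_2\kappa_3$ is acute for
them. Proposition \ref{acute} applies. The direct implication above uses only
such isotopies, so it holds with this same meaning of ``local minimizer''.
\end{proof}

\begin{remark}
The last assertion applies to all of Vianna's exotic monotone tori \cite{V}. In
the monotone case it can also be deduced from \cite{U}, because a monotone
Hamiltonian stationary surface is minimal. No such reduction is available for
non-monotone classes.
\end{remark}

\end{document}
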